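\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Ric{\operatorname{Ric}}
\def\Rm{\operatorname{Rm}}
\def\tr{\operatorname{tr}}
\def\dv{\operatorname{div}}
\def\la{\langle}
\def\ra{\rangle}
\def\p{\partial}
\def\n{\nabla}
\def\e{\varepsilon}
\def\cL{\mathcal{L}}
\def\cE{\mathcal{E}}
\def\cD{\mathcal{D}}
\def\cX{\mathcal{X}}
\def\cZ{\mathcal{Z}}

\begin{document}

\title[Nonuniqueness of Ricci flow from Einstein metrics]{Nonuniqueness of Ricci flow from complete Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth complete Ricci flow need not preserve the Einstein condition. For each $n\ge8$ we give a complete Einstein metric on $\R^{n-2}\times S^2$ which is the initial value of uncountably many smooth complete Ricci flows. These flows are uniformly equivalent to the initial metric, their Ricci curvature and its gradient are bounded, and the time at which they stop being Einstein can be prescribed. For $n\ge9$ the initial metric is volume noncollapsed. Hence the curvature bounds in the uniqueness theorems of Chen-Zhu, Lee-Ma and Lee cannot be replaced by Ricci bounds, and the injectivity radius bound in the theorem of Huang-Peng cannot be replaced by a volume bound.
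\end{abstract}

\maketitle

\section{Introduction}

In this work, we study whether a complete Ricci flow is determined by its initial metric. We consider the simplest possible initial data, a complete metric with $\Ric(g_0)=-\lambda g_0$. It has the obvious solution $(1+2\lambda t)g_0$, and we will show that there can be others.

On noncompact manifolds, Chen and Zhu \cite{CZ} used the harmonic map heat flow to prove uniqueness among complete flows of bounded curvature. Kotschwar \cite{K} gave a proof by an energy method which allows some unbounded curvature. Lee and Ma \cite{LM} treated flows which satisfy $|\Rm|\le C/t$ and are uniformly equivalent to the initial metric. With the aim of reaching such results by the harmonic map heat flow, Huang and Tam \cite{HT} constructed that flow for a general family of domain metrics. For a Ricci flow their curvature hypotheses involve only $\Ric$ and $\n\Ric$. Lee \cite{L} later proved uniqueness under the single assumption $|\Rm|\le C/t$.

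One may also ask for strong uniqueness, where nothing but completeness is assumed of the flows. Chen \cite{C} obtained such results in dimensions two and three, and Topping \cite{T2} settled the case of surfaces. Recently, Huang and Peng \cite[Corollary 1.2]{HP} proved strong uniqueness for a short time in all dimensions, provided that $g_0$ has Ricci curvature bounded below and positive injectivity radius. In the other direction, uniqueness can fail for singular initial data such as cones \cite{AK1,DOS}, or when the initial metric is attained only in a weaker sense \cite{T1}. We do not know of an earlier example where it fails for a smooth complete Einstein metric.

To describe our result, let $(Y^d,g_Y)$ be a complete Ricci-flat manifold. For a symmetric $2$-tensor $h$ write $\Rm(h)_{ij}=R_{iklj}h_{kl}$ in an orthonormal frame, where $R_{1221}$ is a sectional curvature. We will use the following assumptions.

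\begin{itemize}
\item[{\bf(y1)}] The injectivity radius of $Y$ is positive.
\item[{\bf(y2)}] The curvature of $Y$ tends to zero at infinity.
\item[{\bf(y3)}] $Y$ is linearly unstable, that is, $\int_Y|\n h|^2-2\la\Rm(h),h\ra<0$ for some $h\in W^{1,2}$.
\end{itemize}

Put $n=d+4$ and define positive constants $a,b,\lambda,p,q$ by
\begin{equation}\label{e-const}
\begin{gathered}
b=(n+7)a,\qquad \lambda=da^2+b^2,\qquad \lambda+d(a+b)^2=4,\\
p=\tfrac12b(a+b),\qquad q=\tfrac12da(a+b).
\end{gathered}
\end{equation}
Let $(x,r,\theta)$ be cylindrical coordinates on $\R^3$. On $M=\R^3\times\R\times Y$ consider
\begin{equation}\label{e-metric}
g_0=dx^2+dr^2+A^2d\theta^2+\ell^2dy^2+\rho^2g_Y,
\end{equation}
where
$$
A=\sinh r\,(\cosh r)^{\frac\lambda2-1},\qquad \ell=e^{bx}(\cosh r)^q,\qquad \rho=e^{-ax}(\cosh r)^p .
$$

\begin{thm}\label{t-main}
Suppose $Y$ satisfies {\bf(y1)--(y3)}. Then $g_0$ is a smooth complete metric with $\Ric(g_0)=-\lambda g_0$. For any $0\le s<T$ and $\e>0$ there is a smooth complete Ricci flow $g(t)$ on $M\times[0,T]$ such that:
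\begin{enumerate}
\item[(i)] $g(t)=(1+2\lambda t)g_0$ for $0\le t\le s$;
\item[(ii)] there are times $t>s$ arbitrarily close to $s$ at which $g(t)$ is not Einstein;
\item[(iii)] on $M\times[0,T]$ the metrics $\bar g(t)=(1+2\lambda t)^{-1}g(t)$ satisfy
$$
e^{-\e}g_0\le\bar g\le e^{\e}g_0,\qquad |\Ric(\bar g)+\lambda\bar g|_{\bar g}+|\bar\n\Ric(\bar g)|_{\bar g}\le\e .
$$
\end{enumerate}
\end{thm}

Flows with different values of $s$ are not isometric, by (i) and (ii). Taking for $Y$ the Riemannian Schwarzschild metric or a metric of B\"ohm \cite{B}, we have:

\begin{thm}\label{t-all}
For every $n\ge8$ there is a complete Einstein metric $g_0$ on $\R^{n-2}\times S^2$ for which the conclusion of Theorem \ref{t-main} holds. In particular, $g_0$ is the initial value of uncountably many pairwise nonisometric smooth complete Ricci flows. If $n\ge9$, then $g_0$ can be chosen so that $\inf_z\operatorname{Vol}B_{g_0}(z,1)>0$.
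\end{thm}

So the theorems in \cite{CZ,LM,L} become false if $|\Rm|$ is replaced by $|\Ric|+|\n\Ric|$. The theorem in \cite{HP} becomes false if the injectivity radius bound is replaced by a lower bound on the volume of unit balls, even when the Ricci tensor is parallel. Our flows satisfy the assumptions (a1) and (a2) of \cite{HT}. Moreover, the construction provides a harmonic map heat flow of diffeomorphisms, with bounded energy density, from $g(t)$ to the Einstein solution. Thus the gauge can be fixed, and it is the resulting strictly parabolic system that has more than one solution.

The proof is based on the following mechanism. An unstable mode of $Y$ grows at a rate proportional to $\rho^{-2}$. This rate increases so quickly as $x\to\infty$ that a perturbation can come in from infinity in arbitrarily short time. The factor $\ell$ makes the volume grow so fast in the same direction that square integrable perturbations which are independent of $y$ are pointwise small, even when measured at the curvature scale. We solve the linearized equation by a Carleman estimate and duality, as is done in control theory \cite{FI}, and the nonlinear equation by iteration.

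The geometric ingredients come from the physics literature. Putting the Schwarzschild metric into a hyperbolic cusp gives the black string of Chamblin, Hawking and Reall \cite{CHR}. Its instability was found by Gregory \cite{G}, using the separation of variables in Lemma \ref{l-L}(i). There the volume decreases in the direction in which the curvature increases, which is why we need a different background. For flat $Y$, the metric \eqref{e-metric} is a relative of the Horowitz-Myers soliton \cite{HM} of the kind studied by Hervik \cite{He}, and we claim no novelty for it.

Finally, we point out that our method does not decide whether a complete Ricci-flat metric can move under the Ricci flow. Since $g_0$ has unbounded curvature, it also says nothing about strong uniqueness for collapsed initial metrics of bounded curvature.

The plan of the paper is as follows. Section \ref{s-pre} contains the facts we need about $g_0$, about $Y$ and about the linearized operator. In Section \ref{s-linear} we prove the Carleman estimate and solve the inhomogeneous and homogeneous linear equations. In Section \ref{s-flow} we construct the flows and prove the two theorems.

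\section{Preliminary}\label{s-pre}

\subsection{The Einstein metric}\label{ss-metric}

\begin{lma}\label{l-Einstein}
The metric $g_0$ is smooth and complete, and $\Ric(g_0)=-\lambda g_0$.
\end{lma}

\begin{proof}
The function $A$ is odd with $A'(0)=1$, and $\ell,\rho$ are even in $r$. So $g_0$ is smooth, and it is complete because it is a warped product of complete metrics. Let $u_1,u_2,u_3$ be $\log A,\log\ell,\log\rho$, with multiplicities $d_1=d_2=1$, $d_3=d$. By \eqref{e-const},
$$
U:=\sum d_iu_i=(b-da)x+\log(\sinh r\cosh r).
$$
On functions of $(x,r)$ the Laplacian of $g_0$ is
\begin{equation}\label{e-cL}
\cL=\p_x^2+(b-da)\p_x+\p_r^2+(\coth r+\tanh r)\p_r .
\end{equation}
The three fibers are Ricci-flat and the base $dx^2+dr^2$ is flat. Hence the Einstein equations are
$$
\cL u_i=\lambda,\qquad \p^2U+\sum d_i\,du_i\otimes du_i=\lambda(dx^2+dr^2).
$$
Since $\cL\log\sinh r=\cL\log\cosh r=2$, the functions $\cL u_i$ are the constants $\lambda$, $b(b-da)+2q$ and $-a(b-da)+2p$. All three equal $\lambda$. The $xx$, $xr$ and $rr$ components of the left side of the second equation are
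$$
b^2+da^2,\qquad bq-dap,\qquad \lambda+\Big(\big(\tfrac\lambda2-1\big)^2-1+q^2+dp^2\Big)\tanh^2r .
$$
These are $\lambda,0,\lambda$, because $q^2+dp^2=\frac14d(a+b)^2\lambda=\frac14(4-\lambda)\lambda$.
\end{proof}

The metric $g_3=dx^2+dr^2+A^2d\theta^2$ on $\R^3$ has bounded geometry, meaning positive injectivity radius and bounded derivatives of curvature of all orders. Indeed, for $r\ge1$ the function $A$ is bounded below and all derivatives of $\log A$ are bounded. The covariant derivatives of $\log\ell$ and $\log\rho$ of positive order are bounded as well. By {\bf(y1)}, {\bf(y2)} and the estimates of Shi \cite{S}, $Y$ also has bounded geometry.

We will work on the quotient
$$
N=B\times Y,\qquad B=\R^3\times(\R/\mathbb Z),
$$
and lift the result to $M$ at the end. A tensor on $N$ is called {\it invariant} if it is invariant under the translations in $\theta$ and $y$. A function on $\R^3$ is called invariant if it is independent of $\theta$. The volume element is $dV=d\nu\,dy\,dV_Y$, where $d\nu$ is the Lebesgue measure of $\R^3$ multiplied by
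$$
\varpi=e^{(b-da)x}\,\frac{\sinh r\cosh r}{r}.
$$
On invariant functions, \eqref{e-cL} agrees with the Euclidean operator $\Delta+\n\log\varpi\cdot\n$, which we also denote by $\cL$. It is symmetric with respect to $\nu$, and all Euclidean derivatives of $\log\varpi$ of positive order are bounded.

\subsection{Unstable Ricci-flat manifolds}
The next lemma is known, see \cite{GPY} for $d=4$ and \cite{HHS,AK2} for $d=5,6$. We include the short verification.

\begin{lma}\label{l-Y}
For $d=4,5,6$ there is a complete Ricci-flat metric on $\R^{d-2}\times S^2$ satisfying {\bf(y1)--(y3)}. For $d=5,6$ it has Euclidean volume growth.
\end{lma}

\begin{proof}
For $d=4$ take the Schwarzschild metric $f\,d\vartheta^2+f^{-1}ds^2+s^2g_{S^2}$, where $f=1-1/s$, $s\ge1$ and $\vartheta$ has period $4\pi$. It satisfies {\bf(y1)} and {\bf(y2)}. In the obvious orthonormal frame the two factors have sectional curvature $s^{-3}$, and the mixed planes have curvature $-\frac12s^{-3}$. For $h=\phi(s)\operatorname{diag}(1,1,-1,-1)$ we have
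$$
|\n h|^2=4f\phi'^2+16fs^{-2}\phi^2,\qquad \la\Rm(h),h\ra=8s^{-3}\phi^2 .
$$
So the integral in {\bf(y3)} is a positive multiple of
$$
\int_1^\infty\big(s(s-1)\phi'^2+4(1-2/s)\phi^2\big)\,ds,
$$
which equals $-7/30$ for $\phi=s^{-3}$.

For $d=5,6$, B\"ohm \cite{B} constructed a complete Ricci-flat metric on $\R^{d-2}\times S^2$ whose blow-downs converge smoothly, away from the vertex, to the Ricci-flat cone $ds^2+s^2(g_1+g_2)$ over $S^{d-3}\times S^2$. This gives {\bf(y1)}, {\bf(y2)} and the volume growth. On the cone let $h=\phi(s)s^2\big(\frac{g_1}{d-3}-\frac{g_2}2\big)$. The integral in {\bf(y3)} is then a positive multiple of
$$
\int_0^\infty\big(\phi'^2-2(d-2)s^{-2}\phi^2\big)s^{d-1}ds .
$$
As $2(d-2)$ exceeds the sharp Hardy constant $(d-2)^2/4$, this is negative for some $\phi\in C_c^\infty(0,\infty)$. The sign is invariant under scaling, so {\bf(y3)} follows from the convergence.
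\end{proof}

From now on $Y$ is any manifold satisfying {\bf(y1)--(y3)}. The operator $L_Y=\Delta+2\Rm$ on symmetric $2$-tensors is self-adjoint and bounded above. By {\bf(y2)} and Weyl's theorem its essential spectrum lies in $(-\infty,0]$. By {\bf(y3)} its positive spectrum is nonempty, so it consists of a finite or infinite sequence of eigenvalues $\mu_1\ge\mu_2\ge\dots>0$. Let $\kappa_j$ be corresponding orthonormal eigentensors. All their derivatives are in $L^2$. Since $Y$ is Ricci-flat,
$$
\Delta\tr\kappa_j=\mu_j\tr\kappa_j,\qquad \Delta\dv\kappa_j=\mu_j\dv\kappa_j .
$$
The rough Laplacian is nonpositive, and hence $\tr\kappa_j=0$ and $\dv\kappa_j=0$.

\subsection{The linearized operator}
On $(N,g_0)$ let
$$
Lh=\Delta h+2\Rm(h),\qquad \cE(h)=\int_N\big(|\n h|^2-2\la\Rm(h),h\ra\big)dV .
$$
Let $\cD$ be the space of smooth invariant symmetric $2$-tensors which are supported over a compact subset of $B$ and have all derivatives in $L^2$. Put $\hat\kappa_j=\rho^2\kappa_j$, and for $h\in\cD$ define
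$$
h_j=\int_Y\la h,\hat\kappa_j\ra\,dV_Y,\qquad \Pi h=\sum_jh_j\hat\kappa_j .
$$
Each $h_j$ is an invariant function in $C_c^\infty(\R^3)$. The operator $\Pi$ is an orthogonal projection in $L^2$ and commutes with multiplication by functions of $(x,r)$. It preserves $\cD$, since a spectral projection of $L_Y$ is bounded on every Sobolev space $W^{k,2}(Y)$. We have
\begin{equation}\label{e-Parseval}
\|h\|^2_{L^2(N)}=\|h-\Pi h\|^2_{L^2(N)}+\sum_j\|h_j\|^2_{L^2(\nu)} .
\end{equation}

\begin{lma}\label{l-L}
{\rm(i)} For any smooth invariant function $u$ on $\R^3$, the tensor $u\hat\kappa_j$ is trace free and divergence free, and
$$
L(u\hat\kappa_j)=(\cL u+\mu_j\rho^{-2}u)\hat\kappa_j .
$$

{\rm(ii)} For $h\in\cD$ we have $(Lh)_j=(\cL+\mu_j\rho^{-2})h_j$ and $L\Pi h=\Pi Lh$.

{\rm(iii)} There is a constant $C$ such that $\cE(h)\ge-C\|h\|^2_{L^2}$ for all $h\in\cD$ with $\Pi h=0$.
\end{lma}

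\begin{proof}
Regard $N$ as a warped product over $B$ with fiber $Y$, and let $Z=\n\log\rho$, which is bounded. Take an orthonormal frame $e_\alpha$ on $B$ and let $e_i=\rho^{-1}\epsilon_i$, with $\epsilon_i$ orthonormal on $Y$. Write
$$
k_{ij}=h(e_i,e_j),\qquad w_{\alpha i}=h(e_\alpha,e_i),\qquad w_{Zi}=h(Z,e_i),
$$
and view these as tensors on $(Y,g_Y)$ depending on a point of $B$. The formulas for the connection of a warped product give $(\n_\alpha h)_{ij}=e_\alpha(k_{ij})$ and
\begin{equation}\label{e-conn}
\begin{split}
(\n_lh)_{ij}&=\rho^{-1}\n^Y_lk_{ij}+\delta_{li}w_{Zj}+\delta_{lj}w_{Zi},\\
(\n_lh)_{\alpha j}&=\rho^{-1}\n^Y_lw_{\alpha j}-Z_\alpha k_{lj}+\delta_{lj}h(e_\alpha,Z).
\end{split}
\end{equation}

(i) Drop the index $j$ and let $h'=u\hat\kappa$. Up to symmetry, the nonzero components of $\n h'$ are
$$
(\n_\alpha h')_{ij}=u_\alpha\kappa_{ij},\quad (\n_lh')_{ij}=\rho^{-1}u\n_l^Y\kappa_{ij},\quad (\n_lh')_{\alpha j}=-uZ_\alpha\kappa_{lj}.
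$$
Thus $h'$ is trace free and divergence free. For compactly supported $h$, the terms of $\la\n h',\n h\ra$ which do not involve $k$ integrate to zero over $Y$, because $\tr\kappa=0$ and $\dv\kappa=0$. Hence
$$
\int_Y\la\n h',\n h\ra=\int_Y\big(u_\alpha\, e_\alpha\la\kappa,k\ra+\rho^{-2}u\la\n^Y\kappa,\n^Yk\ra+2|Z|^2u\la\kappa,k\ra\big).
$$
By the curvature formulas for a warped product and $\tr\kappa=0$, the tensor $\Rm(h')$ is purely vertical, with components $u(\rho^{-2}\Rm_Y(\kappa)+|Z|^2\kappa)$. When we subtract $2\la\Rm(h'),h\ra$, the terms with $|Z|^2$ cancel. Integrating over $B$ gives (i).

(ii) The first identity follows from (i) and the symmetry of $L$ on $\cD$. It implies $\Pi L=\Pi L\Pi$. Taking adjoints gives $L\Pi=\Pi L\Pi$.

(iii) By \eqref{e-conn}, since the mixed components occur twice in $|\n h|^2$,
$$
|\n h|^2\ge\rho^{-2}|\n^Yk|^2+4\rho^{-1}\la\dv_Yk,w_Z\ra+\rho^{-2}|\n^Yw|^2-C|h|^2 .
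$$
After integration by parts over $Y$, the second term is bounded below by $-\rho^{-2}|\n^Yw|^2-C|k|^2$. The curvature tensor of $g_0$ is the sum of a bounded tensor and the vertical tensor with components $\rho^{-2}\Rm_Y$. Therefore
$$
\cE(h)\ge\int_B\rho^{-2}\int_Y\big(|\n^Yk|^2-2\la\Rm_Y(k),k\ra\big)dV_Y\,d\nu\,dy-C\|h\|^2_{L^2}.
$$
If $\Pi h=0$, then $k$ is orthogonal to all $\kappa_j$ on each fiber, so the inner integral is nonnegative.
\end{proof}

\section{Results on the linear equation}\label{s-linear}

Fix a smooth nonincreasing function $\psi(x)$ with $\psi=-bx/2$ for $x\le-1$ and $\psi=0$ for $x\ge1$. It will compensate for the decay of $\ell$ as $x\to-\infty$. For $\tau>0$ let
$$
\Theta(t)=\tau t^{-2}.
$$
Unless stated otherwise, $\|\cdot\|$ and $(\cdot,\cdot)$ denote the norm and inner product of $L^2(\R^3\times(0,T),d\nu\,dt)$ for functions, and of $L^2(N\times(0,T))$ for tensors.

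\subsection{A Carleman estimate}

\begin{prop}\label{p-Carleman}
For every $T>0$ there is $\tau_0$ with the following property. If $\tau\ge\tau_0$, $0<\mu\le\mu_1$ and $V=\mu\rho^{-2}$, then
$$
\|e^{-2\Theta-\psi}\phi\|\le\|e^{-\Theta-\psi}(\p_t+\cL+V)\phi\|
$$
for all $\phi\in C_c^\infty(\R^3\times(-\infty,T))$.
\end{prop}

\begin{proof}
All derivatives in this proof are Euclidean.

{\it Step 1: the weight.} Choose $R>0$ and $0<\delta\le1$ such that
\begin{equation}\label{e-Rdelta}
2p/R+4\delta(a^2+p^2)\le a^2 .
\end{equation}
We replace $\log V$ by the following function, whose Hessian is small:
$$
W=\log\mu+2ax-2p\sqrt{r^2+R^2}.
$$
With $c_0=2p(R+\log2)$, and using the operator norm for the Hessian, we have
\begin{equation}\label{e-W}
\begin{gathered}
e^W\le V\le e^{W+c_0},\qquad \n W\cdot\n V\ge4a^2V,\\
|\n W|^2\le4(a^2+p^2),\qquad |\n^2W|\le2p/R .
\end{gathered}
\end{equation}
Let $G(z)=-\int_z^\infty(\cosh\delta s)^{-1}ds$. Then $-\pi/\delta\le G\le0$, all derivatives of $G$ are bounded, and
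\begin{equation}\label{e-G}
|G''|\le\delta G',\qquad G'(z)\ge e^{-|z|}.
\end{equation}
Let $0\le\chi\le1$ be smooth, with $\chi(z)=1$ for $z\le-c_0-1$ and $\chi(z)=0$ for $z\ge-c_0$. Put
$$
K=2a^{-2}e^{2c_0+2},\qquad K_0=8+4T\sup|\psi''|,
$$
and define
$$
\omega=\tau t^{-3},\qquad z=W-\log\omega,
$$
$$
\Phi=-\Theta-\psi+\frac KtG(z),\qquad m=\frac{4a^2KG'(z)+K_0\chi(z)}t .
$$

Below, $C$ and the constants in $O(\cdot)$ may depend on $T$ but not on $\tau$ or $\mu$. Note that $z_t=3/t$ and that the spatial derivatives of $z$ of positive order are bounded. So $m$ and the spatial derivatives of $\Phi$ and $m$ of positive order are $O(t^{-1})$, and
\begin{equation}\label{e-Phi}
\Phi_t=2\omega+O(t^{-2}),\quad \n\Phi_t=O(t^{-2}),\quad \Phi_{tt}=-\frac{6\omega}t+O(t^{-3}).
\end{equation}

{\it Step 2: integration by parts.} Let $v=e^\Phi\phi$. It has compact support in space, vanishes near $t=T$ and vanishes to infinite order at $t=0$. So no boundary terms will occur. We have
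$$
e^\Phi(\p_t+\cL+V)\phi=Sv+Jv,
$$
where
$$
S=\cL+\mathcal V,\qquad \mathcal V=V+|\n\Phi|^2-\Phi_t,\qquad J=\p_t-2\n\Phi\cdot\n-\cL\Phi .
$$
Integration by parts gives
\begin{align*}
2(Sv,Jv)&=\iint4\n^2\Phi(\n v,\n v)+\big(2\n\Phi\cdot\n\mathcal V-\mathcal V_t-\cL^2\Phi\big)v^2,\\
-(Sv,mv)&=\iint m|\n v|^2-\big(m\mathcal V+\tfrac12\cL m\big)v^2 .
\end{align*}
Since $\|Sv\|^2\ge-(Sv,mv)-\frac14\|mv\|^2$, we obtain from \eqref{e-Phi} that
\begin{equation}\label{e-main-C}
\begin{split}
\|Sv+Jv\|^2\ge{}&\iint4\n^2\Phi(\n v,\n v)+m|\n v|^2\\
&+\iint\Big(2\n\Phi\cdot\n V+m(2\omega-V)-\frac{6\omega}t-Ct^{-3}\Big)v^2 .
\end{split}
\end{equation}

{\it Step 3: positivity.} By \eqref{e-Rdelta}, \eqref{e-W} and \eqref{e-G}, the eigenvalues of $\n^2\Phi$ are at least $-a^2KG'(z)/t-|\psi''|$. Where $\psi''\ne0$ we have $x\le1$, so $e^z\le\mu_1e^{2a}T^3/\tau$. For large $\tau$ this gives $\chi(z)=1$ there. By the choice of $K_0$, the first integrand in \eqref{e-main-C} is nonnegative.

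Since $\psi'\le0$ and $\p_xV>0$, we have $2\n\Phi\cdot\n V\ge8a^2KG'(z)V/t$. Where $\chi(z)\ne0$ we have $V\le\omega e^{z+c_0}\le\omega$. Hence
$$
2\n\Phi\cdot\n V+m(2\omega-V)\ge\frac{4a^2KG'(z)V+K_0\chi(z)\omega}t .
$$
The numerator is at least $8\omega$. This is clear if $z\le-c_0-1$. Otherwise
$$
G'(z)V\ge\omega e^{z-|z|}\ge\omega e^{-2c_0-2},
$$
and it follows from the choice of $K$. So the coefficient of $v^2$ in \eqref{e-main-C} is at least $2\tau t^{-4}-Ct^{-3}$, which is at least $1$ for large $\tau$. We conclude that
$$
\|e^\Phi\phi\|\le\|e^\Phi(\p_t+\cL+V)\phi\| .
$$
If also $\tau\ge\pi KT/\delta$, then $-2\Theta\le\Phi+\psi\le-\Theta$. This proves the proposition.
\end{proof}

\subsection{The inhomogeneous equation}
Functions and tensors given for $0<t<T$ are extended by zero to $t\le0$, and equations are understood in the sense of distributions for $-\infty<t<T$. This includes the zero initial condition.

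\begin{prop}\label{p-solve}
Let $T>0$ and let $\tau$ be sufficiently large.
\begin{enumerate}
\item[(i)] For each invariant function $f$ with $\|e^{2\Theta+\psi}f\|<\infty$ there is an invariant solution of $(\p_t-\cL-\mu_1\rho^{-2})u=f$ with
$$\|e^{\Theta+\psi}u\|\le\|e^{2\Theta+\psi}f\| .$$
\item[(ii)] There is a linear map $\mathcal G$ which assigns to each invariant symmetric $2$-tensor $f$ with $\|e^{2\Theta+\psi}f\|<\infty$ an invariant solution $h=\mathcal Gf$ of $(\p_t-L)h=f$ with
$$\|e^{\Theta+\psi}h\|\le\|e^{2\Theta+\psi}f\| .$$
\end{enumerate}
\end{prop}

\begin{proof}
We begin with (ii). Let $\phi$ be a smooth invariant tensor with compact support in $N\times(-\infty,T)$. We claim that
\begin{equation}\label{e-dual}
\|e^{-2\Theta-\psi}\phi\|\le\|e^{-\Theta-\psi}(\p_t+L)\phi\| .
\end{equation}
By \eqref{e-Parseval} and Lemma \ref{l-L}(ii), it suffices to treat the functions $\phi_j$ and the tensor $\phi'=\phi-\Pi\phi$ separately. For $\phi_j$ the estimate is Proposition \ref{p-Carleman}. For $\phi'$ let $v=e^{-\Theta-\psi}\phi'$, so that $\Pi v=0$. By Lemma \ref{l-L}(iii),
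\begin{align*}
-\big(e^{-\Theta-\psi}(\p_t+L)\phi',v\big)&=\int_0^T\cE(v)\,dt+\iint(2\tau t^{-3}-\psi'^2)|v|^2\\
&\ge(2\tau T^{-3}-C)\|v\|^2\ge\|v\|^2
\end{align*}
for large $\tau$. The Cauchy-Schwarz inequality and $\Theta\ge0$ now give \eqref{e-dual}.

By \eqref{e-dual}, the functional
$$
-e^{-\Theta-\psi}(\p_t+L)\phi\longmapsto(f,\phi)
$$
is well defined on a subspace of $L^2(N\times(0,T))$, and its norm is at most $\|e^{2\Theta+\psi}f\|$. It is represented by a unique element $F$ in the closure of that subspace. This element is invariant and depends linearly on $f$. The tensor $h=e^{-\Theta-\psi}F$ satisfies the required bound, and
$$
-(h,(\p_t+L)\phi)=(f,\phi)
$$
for all invariant test tensors $\phi$. Averaging over $\theta$ and $y$ gives the same identity for all test tensors. This proves (ii). Part (i) follows from Proposition \ref{p-Carleman} by the same duality argument.
\end{proof}

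\subsection{The homogeneous equation}
The bound in Proposition \ref{p-solve}(i) is uniform, although the equation has solutions which grow arbitrarily fast. We use this to produce a nonzero solution with zero initial value.

\begin{prop}\label{p-kernel}
Let $V=\mu_1\rho^{-2}$ and $T>2$. There is a smooth invariant solution of
$$
\p_tu=\cL u+Vu\quad\text{on }\R^3\times(-\infty,T)
$$
such that $\|e^\psi u\|<\infty$, $u=0$ for $t\le1$, and $u$ does not vanish identically for $t<2$.
\end{prop}

\begin{proof}
We may use complex valued functions and take the real or imaginary part at the end. We first work on the time interval $(0,1)$, and $\|\cdot\|$ refers to this interval until the last paragraph.

The operator $\cL+V$ on invariant functions in $C^\infty_c(\R^3)$ is real and symmetric in $L^2(\nu)$. By von Neumann's theorem \cite[Theorem X.3]{RS} it has a self-adjoint extension $\mathcal A$. Translating a fixed bump function along the $x$-axis shows that $\mathcal A$ is not bounded above. So there are arbitrarily large $E$ for which the spectral subspace of $[E,E+1]$ contains a unit vector $\phi$. Let $U=e^{(t-1)\mathcal A}\phi$. It solves $\p_tU=\cL U+VU$ in the sense of distributions, and hence is smooth. For $t\le1$,
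\begin{gather*}
e^{(E+1)(t-1)}\le\|U(t)\|_{L^2(\nu)}\le e^{E(t-1)},\\
\|(\mathcal A-E)U(t)\|_{L^2(\nu)}\le\|U(t)\|_{L^2(\nu)}.
\end{gather*}
In particular $\|U\|\ge cE^{-1/2}$.

Let $D\ge1$, and suppose $E\ge2\sup_{x\le D+2}V$. Take $0\le\zeta(x)\le1$ with $\zeta=1$ for $x\le D+1$, $\zeta=0$ for $x\ge D+2$ and $|\zeta'|\le2$. At each time,
$$
\int\big(|\n(\zeta U)|^2+(E-V)\zeta^2|U|^2\big)d\nu\le\int\big(\zeta'^2|U|^2+|U|\,|(\mathcal A-E)U|\big)d\nu .
$$
For a compactly supported cutoff this is an integration by parts. The general case follows by multiplying $\zeta$ by cutoffs whose gradients tend to zero and applying Fatou's lemma. Therefore
\begin{equation}\label{e-local}
\int_{\{x\le D+1\}}\Big(|\n U|^2+\frac E2|U|^2\Big)d\nu\le5\int|U|^2d\nu .
\end{equation}

Choose cutoffs $\eta(t)$ and $\beta(x)$ with values in $[0,1]$ such that $\eta=0$ for $t\le\frac14$, $\eta=1$ for $t\ge\frac12$, $\beta=0$ for $x\le1$, $\beta=1$ for $x\ge D+1$, and $|\beta'|+|\beta''|\le C/D$. Let $u_0=\eta\beta U$ and
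$$
f=(\p_t-\cL-V)u_0=\eta'\beta U-\eta\big(2\beta'\p_xU+(\cL\beta)U\big).
$$
By \eqref{e-local},
$$
\|u_0-U\|\le e^{-E/2}+(10/E)^{1/2}\|U\|,\qquad \|f\|\le Ce^{-E/2}+\frac CD\|U\| .
$$
On the supports of $u_0$ and $f$ we have $\psi=0$ and $\Theta\le16\tau$. So Proposition \ref{p-solve}(i) gives $u_1$ with $(\p_t-\cL-V)u_1=f$ and $\|e^\psi u_1\|\le C\|f\|$. The constants $C$ are independent of $D$ and $E$. Choosing first $D$ and then $E$ large, we get $\|u_1\|<\frac12\|U\|<\|u_0\|$. Thus $u_2=u_0-u_1$ is a nonzero solution of the homogeneous equation for $t<1$. It vanishes for $t\le0$, and $\|e^\psi u_2\|<\infty$.

It remains to extend the time interval. Choose $t_1<t_2<1$ such that $u_2\not\equiv0$ for $t<t_1$. Let $\eta_1(t)$ be a cutoff which equals $1$ for $t\le t_2$ and vanishes near $[1,\infty)$. Apply Proposition \ref{p-solve}(i) on $(t_1,t_1+T)$ to the source $\eta_1'u_2$, which vanishes for $t\le t_2$. We obtain a solution $u_3$ with $e^\psi u_3\in L^2$ and $u_3=0$ for $t\le t_1$. Then $\eta_1u_2-u_3$ solves the homogeneous equation for $t<T$ and agrees with $u_2$ for $t\le t_1$. It is smooth by interior regularity. Delaying it by one unit of time gives $u$.
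\end{proof}

\section{Nonuniqueness of the Ricci flow}\label{s-flow}

\subsection{The Ricci-DeTurck flow}
The metric $g_0$ is a stationary solution of the normalized Ricci-DeTurck flow
\begin{equation}\label{e-RDT}
\p_t\hat g=-2\Ric(\hat g)-2\lambda\hat g+\operatorname{Lie}_\xi\hat g,\qquad \xi^k=\hat g^{ij}\big(\Gamma^k_{ij}(\hat g)-\Gamma^k_{ij}(g_0)\big).
\end{equation}
Write $\hat g=g_0+h$. By \cite[Lemma 2.1]{S} and the Einstein equation, \eqref{e-RDT} is the strictly parabolic system
\begin{equation}\label{e-h}
\begin{gathered}
(\p_t-L)h=Q(h),\\
Q(h)=h*\n^2h+\n h*\n h+\Rm*h*h .
\end{gathered}
\end{equation}
Here $\n$ and $\Rm$ belong to $g_0$, and $*$ denotes contractions whose coefficients are universal smooth functions of $h$ for $|h|<1$. The linearization of $\xi$ at $h=0$ is $\dv h-\frac12\n\tr h$.

\subsection{A priori estimates}\label{ss-spaces}
Fix $T>2$, and fix $\tau$ as in Proposition \ref{p-solve}. Let
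$$
\sigma=\min\{1,\rho\}.
$$
For $z=(z_1,y,z_2)\in N$ and $c>0$ put
$$
U(z,c)=B_{g_3}\big(z_1,c\sigma(z)\big)\times(\R/\mathbb Z)\times B_{g_Y}\big(z_2,c\sigma(z)/\rho(z)\big).
$$
Fix a small $c$. On $U(z,2c)$ the functions $\rho,\ell,\sigma,e^\psi$ vary by factors close to $1$. On the lift of this set to $M$ we use normal coordinates on the first ball, the coordinate $y$, and normal coordinates on the second ball. We multiply them by $1/\sigma(z)$, $\ell(z)/\sigma(z)$ and $\rho(z)/\sigma(z)$ respectively. By the bounds in Section \ref{ss-metric}, the coefficients of $\sigma(z)^{-2}g_0$ in these coordinates are uniformly positive definite and have bounded derivatives of all orders, uniformly in $z$. They do not depend on $y$.

Choose a maximal family of points $z_i$ such that the sets $U(z_i,c/8)$ are disjoint. Then the sets $U(z_i,c/2)$ cover $N$. Write $U_i=U(z_i,c)$, $U_i^*=U(z_i,2c)$ and $\sigma_i=\sigma(z_i)$. By volume comparison in $(\R^3,g_3)$ and in $Y$, each $U_i^*$ meets a bounded number of the others. Define weights $w_i>0$ by
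$$
w_i^2=\sigma_i^2\operatorname{Vol}(U_i)\,e^{2\psi(z_i)} .
$$
We have $\operatorname{Vol}(U_i)\ge C^{-1}\sigma_i^{n-1}\ell(z_i)$. With $x_+=\max\{x,0\}$ we also have $\sigma\ge e^{-ax_+}$, and so
$$
\ell e^{2\psi}\ge C^{-1}e^{bx_+}\ge C^{-1}\sigma^{-b/a}.
$$
Since $b/a=n+7$, this gives
\begin{equation}\label{e-w}
w_i^{-1}\le C\sigma_i^3 .
\end{equation}
This is the reason for our choice of $b$.

Consider invariant symmetric $2$-tensors on $N\times(-\infty,T)$ which vanish for $t\le0$. Fix $0<\alpha<1$. For $k=0,2$ let $[h]_{k;i,t}$ be the parabolic $C^{k+\alpha,(k+\alpha)/2}$ norm of the components of $\sigma_i^{-2}h$ on $U_i\times(-\infty,t]$. It is taken in the coordinates above, with time divided by $\sigma_i^2$. For instance, $[h]_{2;i,t}$ controls $|h|+\sigma|\n h|+\sigma^2|\n^2h|$ on that set. Let $\cX$ and $\cZ$ be the Banach spaces of such tensors with norms
\begin{align*}
\|h\|_\cX&=\sup_{0<t<T}e^{\Theta(t)}\Big(\sum_iw_i^2[h]^2_{2;i,t}\Big)^{1/2},\\
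\|f\|_\cZ&=\sup_{0<t<T}e^{2\Theta(t)}\Big(\sum_i\sigma_i^{-2}w_i^2[f]^2_{0;i,t}\Big)^{1/2}.
\end{align*}
From the definitions and \eqref{e-w},
\begin{equation}\label{e-embed}
[h]_{2;i,t}\le C\sigma_i^3e^{-\Theta(t)}\|h\|_\cX,\qquad \|e^{2\Theta+\psi}f\|\le C\|f\|_\cZ .
\end{equation}

\begin{lma}\label{l-Schauder}
Let $f\in\cZ$, and let $h$ be an invariant solution of $(\p_t-L)h=f$ with $h=0$ for $t\le0$ and $\|e^{\Theta+\psi}h\|<\infty$. Then $h\in\cX$ and
$$
\|h\|_\cX\le C\big(\|f\|_\cZ+\|e^{\Theta+\psi}h\|\big).
$$
In particular, $\mathcal G:\cZ\to\cX$ is bounded.
\end{lma}

\begin{proof}
In the rescaled coordinates, $h$ solves a uniformly parabolic system with scalar principal part, uniformly smooth coefficients and source $\sigma_i^2f$. Apply interior regularity and the interior Schauder estimate \cite{LSU}, with the $L^2$ norm of the solution on the right, on backward cylinders of a fixed size with top time at most $t$. As $h$ is independent of $y$, its mean square over such a cylinder can be computed on $N$. We get
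$$
[h]_{2;i,t}\le C\sigma_i^2\sum_{U_j\cap U_i^*\ne\emptyset}[f]_{0;j,t}+C\big(\sigma_i^2\operatorname{Vol}(U_i)\big)^{-1/2}\|h\|_{L^2(U_i^*\times(0,t))}.
$$
Multiply by $e^{\Theta(t)}w_i$. Since $\Theta$ is decreasing, the last term becomes at most $C\|e^{\Theta+\psi}h\|_{L^2(U_i^*\times(0,T))}$. Neighboring sets have comparable weights, and $\sigma_i\le1$. So the estimate follows by squaring and summing over $i$. The last assertion follows from \eqref{e-embed} and Proposition \ref{p-solve}(ii).
\end{proof}

\begin{lma}\label{l-Q}
If $\|h\|_\cX$ and $\|h'\|_\cX$ are sufficiently small, then
$$
\|Q(h)-Q(h')\|_\cZ\le C\big(\|h\|_\cX+\|h'\|_\cX\big)\|h-h'\|_\cX .
$$
\end{lma}

\begin{proof}
By \eqref{e-h} and scaling,
$$
[Q(h)-Q(h')]_{0;i,t}\le C\sigma_i^{-2}\big([h]_{2;i,t}+[h']_{2;i,t}\big)[h-h']_{2;i,t}.
$$
By \eqref{e-embed} the right side is at most
$$
C\sigma_ie^{-\Theta(t)}\big(\|h\|_\cX+\|h'\|_\cX\big)[h-h']_{2;i,t}.
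$$
Multiply by $e^{2\Theta(t)}\sigma_i^{-1}w_i$, square and sum.
\end{proof}

\subsection{Proof of the main theorems}
Both theorems are consequences of the following result.

\begin{prop}\label{p-RDT}
Let $T>2$. For all sufficiently small $\delta>0$ there is a smooth solution $\hat g=g_0+h$ of \eqref{e-RDT} on $N\times(-\infty,T)$ such that:
\begin{enumerate}
\item[(i)] $h=0$ for $t\le0$;
\item[(ii)] $|\n^jh|\le C_j\delta\sigma^{3-j}$ for all $j\ge0$, with $C_j$ independent of $\delta$;
\item[(iii)] $\Ric(\hat g)+\lambda\hat g\ne0$ at some point of $N\times(0,2)$.
\end{enumerate}
\end{prop}

We postpone its proof to the next subsection.

\begin{proof}[Proof of Theorem \ref{t-main}]
The first assertion is Lemma \ref{l-Einstein}. Apply Proposition \ref{p-RDT} with $T+3$ in place of $T$. Computing in the rescaled coordinates and using $\Ric(g_0)+\lambda g_0=0$, we obtain from (ii) that
\begin{equation}\label{e-Ric}
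|\xi|\le C\delta,\qquad |\Ric(\hat g)+\lambda\hat g|\le C\delta\sigma,\qquad |\hat\n\Ric(\hat g)|\le C\delta .
\end{equation}
Since $g_0$ is complete and $\xi$ is bounded, $-\xi$ generates diffeomorphisms $\varphi_t$ of $N$ with $\varphi_t=\mathrm{id}$ for $t\le0$. The metrics $\tilde g=\varphi_t^*\hat g$ satisfy
\begin{equation}\label{e-NRF}
\p_t\tilde g=-2\big(\Ric(\tilde g)+\lambda\tilde g\big),\qquad \tilde g(t)=g_0\ \text{ for }t\le0 .
\end{equation}
As usual, $\varphi_t$ solves the harmonic map heat flow from $\tilde g(t)$ to $g_0$. By \eqref{e-Ric} and \eqref{e-NRF}, $\tilde g$ obeys the bounds in part (iii) of the theorem if $\delta$ is small. In particular it is complete.

Let $t_*$ be the largest time such that $\tilde g=g_0$ on $(-\infty,t_*]$. By Proposition \ref{p-RDT}(iii), $0\le t_*<2$. By \eqref{e-NRF} there are times $t>t_*$ arbitrarily close to $t_*$ at which $\Ric(\tilde g)\not\equiv-\lambda\tilde g$. At these times $\tilde g$ is not Einstein with any other constant either, by \eqref{e-Ric} and $\inf\sigma=0$.

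Finally let $\gamma(t)=\frac1{2\lambda}\log(1+2\lambda t)\le t$ and
$$
g(t)=(1+2\lambda t)\,\tilde g\big(t_*+\gamma(t)-\gamma(s)\big),\qquad 0\le t\le T .
$$
This is a Ricci flow, and its lift to $M$ satisfies (i)--(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-all}]
For $n=8,9,10$ apply Theorem \ref{t-main} to the manifolds of Lemma \ref{l-Y}. If $n=9,10$, then $Y$ has Euclidean volume growth. By the Bishop-Gromov inequality, every ball of radius $R$ in $Y$ then has volume at least $C^{-1}R^d$. For a fixed small $c$, the unit ball of $M$ about $z=(z_1,y_0,z_2)$ contains
$$
B_{g_3}(z_1,c)\times\{|y-y_0|<c/\ell(z)\}\times B_{g_Y}(z_2,c/\rho(z)).
$$
The volume of this set is bounded below independently of $z$. For $n\ge11$, take the product of the $9$-dimensional flows with the homothetically expanding hyperbolic space of dimension $n-9$ and initial Einstein constant $-\lambda$.
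\end{proof}

\subsection{Proof of Proposition \ref{p-RDT}}

\begin{proof}
Let $u$ be given by Proposition \ref{p-kernel} and put $k=u\hat\kappa_1$. By Lemma \ref{l-L}(i), $k$ is trace free and divergence free, and $(\p_t-L)k=0$. Since $k=0$ for $t\le1$, we have $\|e^{\Theta+\psi}k\|<\infty$. So $k\in\cX$ by Lemma \ref{l-Schauder}, and we normalize it so that $\|k\|_\cX=1$.

By Lemmas \ref{l-Schauder} and \ref{l-Q}, for small $\delta$ the map
$$
h\longmapsto\delta k+\mathcal GQ(h)
$$
is a contraction of the closed ball of radius $2\delta$ in $\cX$. Its fixed point $h$ solves \eqref{e-h} on $N\times(-\infty,T)$, vanishes for $t\le0$, and satisfies
\begin{equation}\label{e-expansion}
\|h-\delta k\|_\cX\le C\delta^2 .
\end{equation}
By \eqref{e-embed}, $[h]_{2;i,t}\le C\delta\sigma_i^3$. In the rescaled coordinates, regard \eqref{e-h} as a linear homogeneous system for $h$ with coefficients depending on $h$ and $\n h$. Repeated use of the interior Schauder estimates shows that $h$ is smooth, also across $t=0$, and that each of its derivatives in these coordinates is bounded by a constant times $\delta\sigma_i^3$. This proves (i) and (ii).

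To prove (iii), choose a point of $N\times(1,2)$ where $\p_tk\ne0$. Such a point exists by Proposition \ref{p-kernel}. Since $\dv k=0$ and $\tr k=0$, it follows from \eqref{e-expansion} that $\xi$ and $\n\xi$ are $O(\delta^2)$ at this point. Hence, by \eqref{e-RDT} and \eqref{e-expansion},
$$
-2\big(\Ric(\hat g)+\lambda\hat g\big)=\p_th-\operatorname{Lie}_\xi\hat g=\delta\,\p_tk+O(\delta^2)
$$
there. This is nonzero for small $\delta$, and the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK1} S. B. Angenent and D. Knopf, {\it Ricci solitons, conical singularities, and nonuniqueness}, Geom. Funct. Anal. 32 (2022).

\bibitem{AK2} S. B. Angenent and D. Knopf, {\it Infinite-dimensional dynamical instabilities of noncompact stationary Ricci flow solutions}, arXiv:2503.12210.

\bibitem{B} C. B\"ohm, {\it Non-compact cohomogeneity one Einstein manifolds}, Bull. Soc. Math. France 127 (1999).

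\bibitem{CHR} A. Chamblin, S. W. Hawking and H. S. Reall, {\it Brane-world black holes}, Phys. Rev. D 61 (2000).

\bibitem{C} B.-L. Chen, {\it Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).

\bibitem{CZ} B.-L. Chen and X.-P. Zhu, {\it Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).

\bibitem{DOS} A. Deruelle, T. Ozuch and F. Schulze, {\it Non self-similar solutions to the Ricci flow coming out of metric cones}, arXiv:2611.16976.

\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov, {\it Controllability of evolution equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{G} R. Gregory, {\it Black string instabilities in anti-de Sitter space}, Classical Quantum Gravity 17 (2000).

\bibitem{GPY} D. J. Gross, M. J. Perry and L. G. Yaffe, {\it Instability of flat space at finite temperature}, Phys. Rev. D 25 (1982).

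\bibitem{HHS} S. Hall, R. Haslhofer and M. Siepmann, {\it The stability inequality for Ricci-flat cones}, J. Geom. Anal. 24 (2014).

\bibitem{He} S. Hervik, {\it Einstein metrics: homogeneous solvmanifolds, generalised Heisenberg groups and black holes}, arXiv:hep-th/0311108.

\bibitem{HM} G. T. Horowitz and R. C. Myers, {\it The AdS/CFT correspondence and a new positive energy conjecture for general relativity}, Phys. Rev. D 59 (1999).

\bibitem{HP} S. Huang and Z. Peng, {\it Pseudolocality and strong uniqueness for complete Ricci flows}, arXiv:2610.18364.

\bibitem{HT} S. Huang and L.-F. Tam, {\it Short time existence for harmonic map heat flow with time-dependent metrics}, J. Geom. Anal. 32 (2022).

\bibitem{K} B. Kotschwar, {\it An energy approach to the problem of uniqueness for the Ricci flow}, Comm. Anal. Geom. 22 (2014).

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, {\it Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.

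\bibitem{L} M.-C. Lee, {\it Uniqueness of Ricci flow with scaling invariant estimates}, arXiv:2503.20292.

\bibitem{LM} M.-C. Lee and J. M. S. Ma, {\it Uniqueness theorem for non-compact mean curvature flow with possibly unbounded curvatures}, Comm. Anal. Geom. 29 (2021).

\bibitem{RS} M. Reed and B. Simon, {\it Methods of modern mathematical physics II}, Academic Press, 1975.

\bibitem{S} W.-X. Shi, {\it Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).

\bibitem{T1} P. M. Topping, {\it Uniqueness and nonuniqueness for Ricci flow on surfaces: reverse cusp singularities}, Int. Math. Res. Not. (2012).

\bibitem{T2} P. M. Topping, {\it Uniqueness of instantaneously complete Ricci flows}, Geom. Topol. 19 (2015).

\end{thebibliography}

\end{document}
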